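\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Fano}{\mathfrak{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
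\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Affine group schemes and automorphisms of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every affine group scheme of finite type over a field is the automorphism group scheme of a smooth Fano variety. Our varieties are the incidence divisors of linear systems attached to configurations of fat points. They are projective bundles over a projective space, and so they are rational of Picard number two. The result also holds for flat group schemes over a principal ideal domain, such as $\mathbb{Z}$. Moreover, the construction works in families, and it realizes the quotient stack of any representation as a full substack of the moduli stack of smooth Fano varieties.
\end{abstract}

\maketitle

\section{Introduction}

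In this article we show that two classes of group schemes coincide, one defined by geometry and the other by linear algebra. The first consists of the automorphism group schemes of smooth Fano varieties. The second consists of all closed subgroup schemes of general linear groups.

Let us first discuss the geometric class. A smooth projective variety $X$ is Fano if $\omega_X^{-1}$ is ample. Its automorphisms then act linearly in a pluri-anticanonical embedding, so the group scheme $\Aut_X$ is affine and of finite type. The groups that occur have been studied in many special situations: see \cite{DI} for del Pezzo surfaces, \cite{KPS,CPS} for threefolds, and \cite{Demazure} for toric varieties. In these situations smoothness is a severe constraint. For example, a smooth hypersurface of degree and dimension at least three has only finitely many automorphisms \cite{MM}. This raises the problem of deciding which group schemes occur when the dimension is allowed to grow.

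On the group-theoretic side, there are several realization theorems without the Fano condition. Brion \cite{Brion} showed that, over an algebraically closed field of characteristic zero, every connected algebraic group is the identity component of the automorphism group of a smooth projective variety. Brion and Schr\"oer \cite{BS} treated connected group schemes over any field, allowing singular varieties. For full automorphism groups, abelian varieties were treated in \cite{LM,BB}, and Florence \cite{Florence} realized every linear algebraic group over a field on a smooth blow-up of a projective space. There are analogous theorems for finite-dimensional algebras \cite{GP,Milne}. None of these results asserts that the anticanonical class is positive, and, to our knowledge, the problem has remained open for Fano varieties.

Our first result solves it over every field. The group scheme is allowed to be disconnected, nonreductive and nonreduced. We prove it in Section~\ref{sec:groups}.

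\begin{theorem}\label{thm:groups}
Let $k$ be a field or, more generally, a principal ideal domain, and let $G$ be a flat affine group scheme of finite type over $k$. There exists a smooth Fano $k$-scheme $X$ (Definition~\ref{def:fano}) such that:
\begin{itemize}
\item[(i).] The automorphism group scheme $\Aut_{X/k}$ is isomorphic to $G$.
\item[(ii).] $X$ is a divisor of bidegree $(d,1)$ in $\PP^n\times\PP^{m-1}$, for some integers $d,n,m$.
\item[(iii).] $X$ is the projectivization of a vector bundle on $\PP^n$. In particular, its fibers over $\Spec k$ are rational and have Picard number two.
\end{itemize}
Consequently, a group scheme over a field is the automorphism group scheme of a smooth Fano variety if and only if it is affine and of finite type.
\end{theorem}

Our second result concerns the moduli stack $\Fano$ of smooth Fano varieties. Many moduli spaces have arbitrary singularities \cite{Vakil} or arbitrary Deligne--Mumford residual gerbes \cite{BL}. The first phenomenon cannot occur for $\Fano$ in characteristic zero, because deformations of Fano manifolds are unobstructed. However, Theorem~\ref{thm:groups} says that $\Fano$ contains the classifying stack of every $G$, and one may ask which other stacks it contains. The next theorem, proved in Section~\ref{sec:stacks}, shows that it contains all linear quotient stacks.

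\begin{theorem}\label{thm:stacks}
Let $k$ and $G$ be as in Theorem~\ref{thm:groups}, and let $R$ be a representation of $G$ on a free $k$-module of finite rank, viewed as an affine space.
\begin{itemize}
\item[(i).] There exists a $G$-equivariant smooth Fano $R$-scheme $\mathcal{X}$ such that, for every $k$-scheme $S$ and all $z,z'\in R(S)$, the action gives a bijection
\[
\{g\in G(S)\mid gz=z'\}\xrightarrow{\ \sim\ }\Isom_S(\mathcal{X}_z,\mathcal{X}_{z'}).
\]
\item[(ii).] The family $\mathcal{X}$ defines a fully faithful morphism of stacks $[R/G]\to\Fano$.
\item[(iii).] For every $G$-stable locally closed subscheme $Z\subseteq\PP(R)$, there is a fully faithful morphism $[Z/G]\to\Fano$.
\end{itemize}
\end{theorem}

The proofs pass through the following chain of constructions:
\[
G\ \longmapsto\ \begin{array}{c}\text{spaces of}\\ \text{forms }\bK\end{array}
\ \longmapsto\ \begin{array}{c}\text{fat points}\\ Y\subseteq\Aff^n\end{array}
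\ \longmapsto\ \begin{array}{c}\text{linear system}\\ L\text{ of degree }d\end{array}
\ \longmapsto\ X=\{(x,[f])\mid f\in L,\ f(x)=0\}.
\]
The first step combines two classical ideas: Chevalley's description of a subgroup as the stabilizer of a space of polynomials, and the encoding of a linear operator by four subspaces \cite{GePo}. The system $L$ consists of the polynomials of degree at most $d$ that are \emph{constant} on $Y$. It determines $Y$ but has no base points, so $X$ is smooth however singular $Y$ may be. The variety $X$ is Fano when $d\leq n$. To obtain this inequality we add many variables, and we keep them rigid by conditions whose number and degrees do not depend on how many variables were added.

We end this introduction with some consequences. Over a field of characteristic $p>0$, finite-dimensional restricted Lie algebras correspond to finite group schemes of height at most one \cite[II, \S7]{DG}. Hence each of them is the algebra of vector fields of a smooth Fano variety with no nontrivial automorphisms over $\overline{k}$. For the trivial group, Theorem~\ref{thm:stacks}(iii) shows that every quasi-projective scheme carries a family of pairwise nonisomorphic smooth Fano varieties without automorphisms. Taking $k=\ZZ$ and the base $\Aff^1$, we find in a single family infinitely many smooth Fano schemes over $\ZZ$ that are pairwise nonisomorphic over $\overline{\mathbb{Q}}$; see \cite{JL} for related finiteness questions about threefolds.

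Two natural questions are not addressed here. We do not know which group schemes occur in Picard number one. Our examples also have very large dimension, and it would be interesting to estimate the smallest dimension in which a given $G$ occurs.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Preliminaries}

This section fixes our conventions and describes the isomorphisms between incidence divisors. Throughout, $k$ is a principal ideal domain, possibly a field, and $A$ is a commutative $k$-algebra.

\subsection{Notation}
For a $k$-module $M$ we write $M_A=M\otimes_k A$. Projective spaces and projective bundles parametrize lines. Let $b_1,\dots,b_n$ be the standard basis of $k^n$, and let $P=k[x_1,\dots,x_n]$ be the coordinate ring of $\Aff^n$. We denote by $P_e$ the module of forms of degree $e$, and by $P_{\leq d}$ the module of polynomials of degree at most $d$. Their base changes are $P_{e,A}$ and $P_{\leq d,A}$. For an ideal $\fa\subseteq P_A$ we put $\fa_{\leq d}=\fa\cap P_{\leq d,A}$. The ideal of a point $p\in k^n$ is $\mm_p\subseteq P_A$.

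We regard $\Aff^n$ as the open set $x_0\neq 0$ in $\PP^n$. Homogenization gives an identification
\[
P_{\leq d,A}=H^0(\PP^n_A,\OO(d)),
\]
and $h\mapsto\diag(1,h)$ identifies $\GL_n$ with a closed subgroup scheme of $\PGL_{n+1}$. We write $g^*f=f\circ g$. An element $g\in\PGL_{n+1}(A)$ is represented by a matrix locally on $\Spec A$, uniquely up to a unit, so $g^*$ is well defined on submodules of $H^0(\PP^n_A,\OO(d))$.

\subsection{Fano schemes and affine group schemes}

\begin{definition}\label{def:fano}
Let $S$ be a $k$-scheme. A \emph{smooth Fano $S$-scheme} is a smooth proper morphism $X\to S$ with geometrically connected fibers such that $\omega_{X/S}^{-1}$ is relatively ample. We denote by $\Fano(S)$ the groupoid of smooth Fano $S$-schemes.
\end{definition}

The relatively ample sheaf $\omega^{-1}_{X/S}$ is compatible with all descent data, so $\Fano$ is a stack for the fppf topology \cite[VIII, Proposition~7.8]{SGA1}. For a smooth Fano $k$-scheme $X$, the group scheme $\Aut_{X/k}$ represents the functor $A\mapsto\Aut_A(X_A)$. We will compute this functor directly. The only fact about group schemes that we need is the following one.

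\begin{proposition}[{\cite[1.4.5]{BT}}]\label{prop:linear}
Every flat affine group scheme of finite type over $k$ is isomorphic to a closed subgroup scheme of $\GL(W)$, for some free $k$-module $W$ of finite rank.
\end{proposition}

Replacing $W$ by $W\oplus(\det W)^{-1}$, we may assume that the group lies in some $\SL_r$. It is then closed in the affine space $M_r$ of $r\times r$ matrices.

\subsection{Linear systems and their incidence divisors}\label{subsec:incidence}
In this subsection we fix integers $2\leq d\leq n$.

\begin{definition}
An \emph{admissible linear system} over $A$ is a direct summand $L\subseteq H^0(\PP^n_A,\OO(d))$ of constant rank $m>n+1$ that generates $\OO(d)$. Its \emph{incidence divisor}
\[
X(L)\subseteq\PP^n_A\times_A\PP(L)
\]
is the zero scheme of the section $(x,f)\mapsto f(x)$ of $\OO(d,1)$.
\end{definition}

\begin{lemma}\label{lem:fano}
Let $L$ be an admissible linear system over $A$. Then $X(L)$ is the projectivization of a vector bundle of rank $m-1$ on $\PP^n_A$, and it is a smooth Fano $A$-scheme.
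\end{lemma}

\begin{proof}
The kernel $\mathcal{M}$ of the surjection $L\otimes\OO\to\OO(d)$ is a vector bundle of rank $m-1$, and $X(L)=\PP(\mathcal{M})$. Thus $X(L)$ is a relative Cartier divisor, and it is smooth and proper over $A$ with geometrically connected fibers. By adjunction, the anticanonical sheaf of each fiber is the restriction of $\OO(n+1-d,m-1)$. It is ample because $d\leq n$.
\end{proof}

If $g\in\PGL_{n+1}(A)$ satisfies $g^*L'=L$, then it induces an isomorphism
\[
\varphi_g\colon X(L)\longrightarrow X(L'),\qquad (x,[f])\longmapsto(gx,[f\circ g^{-1}]).
\]
This assignment respects composition and base change.

\begin{proposition}\label{prop:incidence}
Let $L$ and $L'$ be admissible linear systems over $A$. Then $g\mapsto\varphi_g$ is a bijection
\[
\{g\in\PGL_{n+1}(A)\mid g^*L'=L\}\xrightarrow{\ \sim\ }\Isom_A(X(L),X(L')).
\]
\end{proposition}

\begin{proof}
The projection $X(L)\to\PP^n_A$ is faithfully flat, so $\varphi_g$ determines $g$. Now let $\varphi\colon X(L)\to X(L')$ be an isomorphism. By the uniqueness just proved, it suffices to find $g$ locally on $\Spec A$. All the data are finitely presented, so we may assume that $A$ is noetherian and local.

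Let $H_1$ and $H_2$ be the restrictions of $\OO(1,0)$ and $\OO(0,1)$ to $X(L)$, and define $H_1'$ and $H_2'$ on $X(L')$ in the same way. By Lemma~\ref{lem:fano}, $H_1$ and $H_2$ form a basis of $\Pic X(L)$, and also of the Picard group of the geometric closed fiber. On this fiber both are nef. Neither is ample, since both projections have fibers of positive dimension. They therefore generate the two rays of the nef cone, and $\varphi^*$ maps $\{H_1',H_2'\}$ to $\{H_1,H_2\}$.

The sheaves $\OO(1-d,-1)$ and $\OO(-d,0)$ on $\PP^n_A\times_A\PP(L)$ have no cohomology, the latter because $1\leq d\leq n$. The ideal sequence of $X(L)$ then gives
\[
H^0(X(L),H_1)=H^0(\PP^n_A,\OO(1))\qquad\text{and}\qquad H^0(X(L),H_2)=L^\vee,
\]
and similarly for $L'$. These modules have ranks $n+1$ and $m>n+1$, so $\varphi^*H_i'\cong H_i$ for $i=1,2$. The same equalities show that the two projections are given by the complete linear systems of $H_1$ and $H_2$. Hence $\varphi$ is induced by a matrix $g\in\GL_{n+1}(A)$ and an isomorphism $u\colon L\to L'$.

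The section $(x,f)\mapsto(uf)(gx)$ of $\OO(d,1)$ vanishes on $X(L)$, so it is $c$ times the equation of $X(L)$ for some $c\in A$. In other words,
\[
g^*(uf)=cf\qquad\text{for all }f\in L.
\]
The map $g^*\circ u$ is nonzero modulo the maximal ideal, so $c$ is a unit. It follows that $g^*L'=L$ and $\varphi=\varphi_g$.
\end{proof}

\section{Fat points and automorphisms of Fano varieties}\label{sec:groups}

This section contains the proof of Theorem~\ref{thm:groups}, which has three steps. In Subsection~\ref{subsec:finite} we attach an admissible linear system to a finite subscheme of $\Aff^n$. In Subsection~\ref{subsec:markings} we encode a list of spaces of forms by such a subscheme. In Subsection~\ref{subsec:stabilizer} we find lists with stabilizer $G$ in arbitrarily many variables. The three steps are combined in Subsection~\ref{subsec:proof1}.

\subsection{The linear system of a finite subscheme}\label{subsec:finite}
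We continue to assume that $2\leq d\leq n$.

\begin{definition}\label{def:admissible}
Let $Y\subseteq\Aff^n_A$ be a closed subscheme with ideal $\fa$, and put $B=P_A/\fa$. We say that $Y$ is \emph{$d$-admissible} if:
\begin{enumerate}
\item $B$ is a projective $A$-module of constant finite rank.
\item $\fa\subseteq\mm_0^2$.
\item The restriction map $P_{\leq d-2,A}\to B$ is surjective.
\end{enumerate}
In this case we define
\[
L(Y)=A\cdot 1\oplus\fa_{\leq d}\subseteq P_{\leq d,A}=H^0(\PP^n_A,\OO(d)).
\]
\end{definition}

By condition (3), for each monomial $\mu$ in $x_1,\dots,x_n$ we can choose a polynomial
\begin{equation}\label{eq:reduction}
f_\mu\in P_{\leq d-2,A}\quad\text{with}\quad\mu-f_\mu\in\fa.
\end{equation}

\begin{lemma}\label{lem:system}
If $Y$ is $d$-admissible, then $L(Y)$ is an admissible linear system, and its formation commutes with base change.
\end{lemma}

\begin{proof}
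Evaluation at the origin splits the map $A\to B$, so $B/A$ is projective of constant rank. The module $L(Y)$ is the kernel of the surjection $P_{\leq d,A}\to B/A$. It is therefore a direct summand of constant rank, compatible with base change.

The polynomial $1$ corresponds to the section $x_0^d$, which generates $\OO(d)$ on $\Aff^n_A$. For $\mu$ of degree $d$, the section $\mu-f_\mu$ restricts to $\mu$ on the hyperplane $x_0=0$. These sections generate $\OO(d)$ at every point of that hyperplane. They also show that $\rk L(Y)\geq 1+\rk P_d>n+1$.
\end{proof}

Although $L(Y)$ has no base points, it determines $Y$.

\begin{lemma}\label{lem:recover}
Let $Y$ and $Y'$ be $d$-admissible, and let $g\in\PGL_{n+1}(A)$. If $g^*L(Y')=L(Y)$, then $g(Y)=Y'$. The converse holds when $g\in\GL_n(A)$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:colon}
\fa_{\leq d-1}=\{f\in P_{\leq d-1,A}\mid f\cdot P_{\leq 1,A}\subseteq L(Y)\}.
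\end{equation}
The left side is clearly contained in the right side. If $f$ belongs to the right side, then $f\in L(Y)$, so $f\equiv c\pmod{\fa}$ for some $c\in A$. Since $x_1f\in L(Y)$ as well, we obtain $cx_1\in A+\fa\subseteq A+\mm_0^2$. Hence $c=0$, which proves the claim.

Next we show that the zero scheme in $\PP^n_A$ of $\fa_{\leq d-1}\subseteq H^0(\OO(d-1))$ is $Y$. The elements $\mu-f_\mu$ of \eqref{eq:reduction} with $\deg\mu=d-1$ have no common zero on the hyperplane $x_0=0$. Modulo the ideal that they generate in $P_A$, every polynomial is congruent to one of degree at most $d-2$. Hence, together with $\fa_{\leq d-2}$, they generate $\fa$.

The right side of \eqref{eq:colon} is defined in terms of $L(Y)$ and the multiplication map $H^0(\OO(d-1))\otimes H^0(\OO(1))\to H^0(\OO(d))$. Thus $g^*L(Y')=L(Y)$ implies $g(Y)=Y'$. Conversely, a linear map preserves the degrees of polynomials and fixes the constants. If it maps $Y$ onto $Y'$, then it pulls $L(Y')$ back to $L(Y)$.
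\end{proof}

\subsection{Markings and configurations of fat points}\label{subsec:markings}

\begin{definition}
Let $\be=(e_1,\dots,e_l)$ be a sequence of integers with $3\leq e_1<\dots<e_l$. A \emph{marking of type $\be$} on $A^n$ is a tuple $\bK=(K_1,\dots,K_l)$ in which $K_j\subseteq P_{e_j,A}$ is a direct summand of constant positive corank. We put
\[
d(\be)=14+\sum_{j=1}^l(e_j+1).
\]
\end{definition}

The integer $d(\be)$ does not depend on $n$. For the rest of this subsection we set $d=d(\be)$ and assume that $n\geq d$. In particular, $n\geq l+5$.

\begin{construction}\label{con:points}
Given a marking $\bK$, we define a subscheme $Y_p\subseteq\Aff^n_A$ supported at each of the points $p=0,b_1,\dots,b_{l+5}$, as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
p & \text{ideal of }Y_p & \text{rank over }A & \nu_p\\ \hline
0 & \mm_0^2 & n+1 & 2\\
b_1 & \mm_{b_1}^3 & \binom{n+2}{2} & 3\\
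b_2 & (x_2-1)+\mm_{b_2}^2 & n & 2\\
b_3 & (x_2)+\mm_{b_3}^2 & n & 2\\
b_4 & (x_4-1,\,x_5)+\mm_{b_4}^2 & n-1 & 2\\
b_5 & (x_4,\,x_5-1)+\mm_{b_5}^2 & n-1 & 2\\
b_{5+j} & \{f\mid f(x+b_{5+j})\in K_j+\mm_0^{e_j+1}\} & \rk P_{\leq e_j}-\rk K_j & e_j+1
\end{array}
\]
In the last row $1\leq j\leq l$. In every row the ideal contains $\mm_p^{\nu_p}$. The schemes $Y_p$ are pairwise disjoint, and we let $Y(\bK)$ be their union.
\end{construction}

The last $l$ components record the marking. The first six will force a projective transformation to be linear and to fix $b_1$.

\begin{lemma}\label{lem:points}
The scheme $Y(\bK)$ is $d$-admissible, and its formation commutes with base change.
\end{lemma}

\begin{proof}
Only condition (3) of Definition~\ref{def:admissible} needs an argument. For any two distinct support points $p$ and $q$, there is a polynomial $\lambda_{pq}$ of degree one with value $1$ at $p$ and value $0$ at $q$. Indeed, we take $x_i$ if $p=b_i$, and $1-x_i$ if $p=0$ and $q=b_i$. The product
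\[
\pi_p=\prod_{q\neq p}\lambda_{pq}^{\nu_q}
\]
is a unit on $Y_p$ and vanishes on every other component. Since $P_{\leq\nu_p-1,A}$ surjects onto the coordinate ring of $Y_p$, so does $\pi_p\cdot P_{\leq\nu_p-1,A}$. The polynomials in this last module have degree at most $\sum_q\nu_q-1=d-2$.
\end{proof}

We now define
\[
X(\bK)=X\bigl(L(Y(\bK))\bigr).
\]
By Lemmas~\ref{lem:fano}, \ref{lem:system} and~\ref{lem:points}, this is a smooth Fano $A$-scheme whose formation commutes with base change. Using Proposition~\ref{prop:incidence}, we regard $\Isom_A(X(\bK),X(\bK'))$ as a subset of $\PGL_{n+1}(A)$.

\begin{proposition}\label{prop:markings}
Let $\bK$ and $\bK'$ be markings of type $\be$ on $A^n$, where $n\geq d(\be)$.
\begin{enumerate}
\item Every element of $\Isom_A(X(\bK),X(\bK'))$ is a linear map $h\in\GL_n(A)$ such that $hb_1=b_1$ and $h^*K_j'=K_j$ for all $j$.
\item Suppose that $h\in\GL_n(A)$ has the block form $\diag(1_{l+5},h_0)$ and that $h^*K_j'=K_j$ for all $j$. Then $h\in\Isom_A(X(\bK),X(\bK'))$.
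\end{enumerate}
\end{proposition}

\begin{proof}
Write $Y=Y(\bK)$ and $Y'=Y(\bK')$. A map $h$ as in (2) fixes all the support points and the coordinates $x_2,x_4,x_5$. It therefore maps each $Y_p$ onto $Y'_p$, and (2) follows from Lemma~\ref{lem:recover}.

The conclusions of (1) can be checked after localization, so we assume that $A$ is local. Let $g\in\Isom_A(X(\bK),X(\bK'))$, and represent it by a matrix. By Lemma~\ref{lem:recover} we have $g(Y)=Y'$. The $Y_p$ are the connected components of $Y$, and $g$ maps each of them onto a component of $Y'$ of the same rank. For both markings, the rank of the component at $b_{5+j}$ lies in the interval $(\rk P_{\leq e_j-1},\rk P_{\leq e_j}]$. These intervals are pairwise disjoint, and they lie above $\rk P_{\leq 2}=\binom{n+2}{2}$. Comparing with the table in Construction~\ref{con:points}, we find that $g(Y_p)=Y'_p$ for all $p$, except that $g$ might exchange the components at $b_2$ and $b_3$, or those at $b_4$ and $b_5$.

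We first show that $g$ is affine. The modules of linear forms on $\PP^n_A$ that vanish on the components at $b_2,b_3,b_4,b_5$ are, respectively,
\[
\langle x_2-x_0\rangle,\qquad\langle x_2\rangle,\qquad\langle x_4-x_0,\,x_5\rangle,\qquad\langle x_4,\,x_5-x_0\rangle.
\]
Hence $g^*$ preserves the sum $\langle x_0,x_2\rangle$ of the first two, and the sum $\langle x_0,x_4,x_5\rangle$ of the last two. It then preserves their intersection $\langle x_0\rangle$. Thus $g$ is an affine transformation of $\Aff^n_A$. Let $h\in\GL_n(A)$ be its linear part.

Next we show that $g$ fixes the $A$-points $0$ and $b_1$. Let $p$ be one of them and put $\nu=\nu_p$, so that $g^*\mm_p^\nu=\mm_p^\nu$. Write
\[
g^*(x_i-x_i(p))=y_i+a_i,\qquad\text{where }y_i\in\mm_p\text{ and }a_i\in A.
\]
Then $y_1,\dots,y_n$ are affine coordinates centered at $p$, and $g(p)-p=(a_1,\dots,a_n)$. For $i\neq i'$ we have
\[
(y_i+a_i)(y_{i'}+a_{i'})^{\nu-1}\in\mm_p^\nu.
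\]
The coefficient of the monomial $y_{i'}^{\nu-1}$ in this polynomial is $a_i$, so $a_i=0$. We conclude that $g=h$ and $hb_1=b_1$.

Finally, let $p=b_{5+j}$ and $f\in K_j'$. The polynomial $f(x-p)$ vanishes on $Y'_p$, so $f(hx-p)$ vanishes on $Y_p$. This means that
\[
f(hx+hp-p)\in K_j+\mm_0^{e_j+1}.
\]
Taking the homogeneous part of degree $e_j$ gives $h^*f\in K_j$. The same argument for $h^{-1}$ gives the opposite inclusion, and so $h^*K_j'=K_j$.
\end{proof}

\subsection{Markings with a prescribed stabilizer}\label{subsec:stabilizer}
Fix a flat closed subgroup scheme $G\subseteq\SL_r$. Choose $e\geq 2$ such that the ideal of $G$ in $k[M_r]$ is generated by polynomials of degree at most $e$, and put $e_j=e+j$.

\begin{construction}\label{con:group}
Let $N\geq 1$ be any integer, put $n=2N+r^2$, and write
\[
k^n=k^N\oplus k^N\oplus M_r,
\]
where the first summand has basis $b_1,\dots,b_N$. We define a closed immersion $\rho\colon G\to\GL_n$ by
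\[
\rho(g)(t,t',y)=(t,t',gy).
\]
Let $J$ be the endomorphism of $k^N$ given by $Jb_i=b_{i+1}$ for $i<N$ and $Jb_N=0$. Consider the following nonzero direct summands of $k^n$:
\begin{gather*}
F_1=\{(t,0,0)\},\qquad F_2=\{(0,t,0)\},\qquad F_3=\{(t,t,0)\},\qquad F_4=\{(t,Jt,0)\},\\
F_{4+i}=\{(0,0,y)\mid y\text{ is zero outside its $i$th column}\}\qquad(1\leq i\leq r),\\
F_{r+5}=\{(0,0,y)\mid\text{all columns of $y$ are equal}\}.
\end{gather*}
For $1\leq j\leq r+5$, let $K_j\subseteq P_{e_j}$ be the module of forms vanishing on the linear subscheme $F_j$. Let $K_{r+6}\subseteq P_{e_{r+6}}$ be the module of forms vanishing on the closed subscheme
\[
C=\{b_1\}\times\{0\}\times G\subseteq\Aff^n.
\]
\end{construction}

Each quotient $P_{e_j}/K_j$ is a nonzero finitely generated submodule of the coordinate ring of a flat $k$-scheme. It is therefore free, since $k$ is a principal ideal domain. Thus $(K_1,\dots,K_{r+6})$ is a marking on $k^n$. Its type $(e+1,\dots,e+r+6)$ is independent of $N$.

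\begin{lemma}\label{lem:stabilizer}
An element $h\in\GL_n(A)$ belongs to $\rho(G(A))$ if and only if $hb_1=b_1$ and $h^*K_{j,A}=K_{j,A}$ for all $1\leq j\leq r+6$.
\end{lemma}

\begin{proof}
The action $\rho$ fixes $b_1$ and preserves $F_1,\dots,F_{r+5}$ and $C$. If $A$ is flat over $k$, then $K_{j,A}$ consists of all forms of degree $e_j$ vanishing on the base change of the corresponding subscheme, so it is preserved by $G(A)$. This applies to the universal point of $G$, for which $A=k[G]$. The case of an arbitrary $A$-point follows by base change.

Conversely, suppose that $h$ satisfies the stated conditions. Fix $j\leq r+5$, a vector $v$ in a basis of $F_j$, and a linear form $\lambda$ vanishing on $F_j$. For every $i$, the form $\lambda x_i^{e_j-1}$ lies in $K_j$. Its pullback by $h$ thus vanishes at $v$, that is,
\[
\lambda(hv)\,x_i(hv)^{e_j-1}=0.
\]
The coordinates of $hv$ generate the unit ideal of $A$, and so do their $(e_j-1)$st powers. Hence $\lambda(hv)=0$. This shows that $h(F_{j,A})\subseteq F_{j,A}$.

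Since $h$ preserves $F_1$, $F_2$ and the column spaces $F_{4+i}$, it is block diagonal, say
\[
h=\diag(h_1,h_2,g_1,\dots,g_r).
\]
Preserving $F_3$ gives $h_1=h_2$, and preserving $F_4$ then gives $h_1J=Jh_1$. Because $h_1$ fixes $b_1$, it fixes every $b_i=J^{i-1}b_1$ with $i\leq N$. Thus $h_1=h_2=1_N$. Preserving $F_{r+5}$ shows that all the $g_i$ are equal to a single $g\in\GL_r(A)$. We have found that $h(t,t',y)=(t,t',gy)$.

It remains to see that $g\in G(A)$. Let $\phi\in k[M_r]$ be a polynomial of degree at most $e$ in the ideal of $G$. Its homogenization
\[
\Phi=x_1^{e_{r+6}}\,\phi(y/x_1)
\]
lies in $K_{r+6}$. Hence $h^*\Phi$ vanishes at the point $(b_1,0,1_r)$ of $C$, which says that $\phi(g)=0$. Such polynomials generate the ideal of $G$, so $g\in G(A)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:groups}}\label{subsec:proof1}
We now put the preceding results together.

\begin{proof}
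By Proposition~\ref{prop:linear} and the remark following it, we may assume that $G$ is closed in $\SL_r$. Choose $e$ as in Subsection~\ref{subsec:stabilizer}, and put
\[
l=r+6,\qquad\be=(e+1,\dots,e+l),\qquad d=d(\be).
\]
Let $\bK$ be the marking of Construction~\ref{con:group} with $N=d$. Then $n=2d+r^2\geq d$, so $X=X(\bK)$ is a smooth Fano $k$-scheme. The module $L(Y(\bK))$ is free because $k$ is a principal ideal domain. Parts (ii) and (iii) therefore follow from the definition of $X$ and Lemma~\ref{lem:fano}.

Let $A$ be a $k$-algebra. Then $X_A=X(\bK_A)$, and Proposition~\ref{prop:incidence} identifies $\Aut_A(X_A)$ with a subgroup of $\PGL_{n+1}(A)$. By Proposition~\ref{prop:markings}(1) and Lemma~\ref{lem:stabilizer}, this subgroup is contained in $\rho(G(A))$. Conversely, every element of $\rho(G(A))$ preserves $\bK_A$ by Lemma~\ref{lem:stabilizer}. It has the block form required in Proposition~\ref{prop:markings}(2), because $N\geq l+5$. Hence
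\[
G(A)\longrightarrow\Aut_A(X_A),\qquad g\longmapsto\varphi_{\rho(g)},
\]
is an isomorphism of groups. It is functorial in $A$, which proves (i).

The last assertion of the theorem follows, since every group scheme over a field is flat, and the automorphism group scheme of a smooth Fano variety is affine and of finite type.
\end{proof}

\section{Quotient stacks and the moduli of Fano varieties}\label{sec:stacks}

We turn to Theorem~\ref{thm:stacks}. In Subsection~\ref{subsec:family} we add to the marking of Construction~\ref{con:group} one more space of forms, which varies with a point of the representation. In Subsection~\ref{subsec:descent} we pass from equivariant families to quotient stacks. The theorem is deduced in Subsection~\ref{subsec:proof2}.

\subsection{A family of markings over a representation}\label{subsec:family}
Let $R$ be a representation of $G$ on a free $k$-module of finite rank, and let $W$ be as in Proposition~\ref{prop:linear}. We embed $G$ in $\SL_r$ through the representation
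\[
k^r=R\oplus W\oplus\det(R\oplus W)^{-1}.
\]
Choose $e$ as in Subsection~\ref{subsec:stabilizer}, and this time put
\[
l=r+7,\qquad\be=(e+1,\dots,e+l),\qquad N=d(\be).
\]
Let $\rho$ and $K_1,\dots,K_{r+6}$ be given by Construction~\ref{con:group} for this value of $N$.

For $z\in R(A)$, let $\iota(z)\in M_r(A)$ be the matrix whose first column is $z$ and whose other columns are zero. We define
\[
v(z)=(b_1,0,\iota(z))\in A^n\qquad\text{and}\qquad K_l(z)=\{f\in P_{e_l,A}\mid f(v(z))=0\}.
\]
The form $x_1^{e_l}$ takes the value $1$ at $v(z)$, so $K_l(z)$ is a direct summand of corank one. Hence
\[
\bK(z)=(K_{1,A},\dots,K_{r+6,A},K_l(z))
\]
is a marking of type $\be$ on $A^n$, and its formation commutes with base change.

\begin{proposition}\label{prop:family}
For all $z,z'\in R(A)$, the map $g\mapsto\varphi_{\rho(g)}$ is a bijection
\[
\{g\in G(A)\mid gz=z'\}\xrightarrow{\ \sim\ }\Isom_A\bigl(X(\bK(z)),X(\bK(z'))\bigr).
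\]
\end{proposition}

\begin{proof}
We have $n\geq N=d(\be)\geq l+5$. By Proposition~\ref{prop:markings} and Lemma~\ref{lem:stabilizer}, the right side consists of the elements $\rho(g)$, with $g\in G(A)$, such that
\[
\rho(g)^*K_l(z')=K_l(z).
\]
Since $\rho(g)v(z)=v(gz)$, we have $\rho(g)^*K_l(gz)=K_l(z)$. The displayed condition is thus equivalent to $K_l(z')=K_l(gz)$.

It remains to observe that $K_l(z)$ determines $z$. Indeed, if $\xi$ is a coordinate function on $M_r$, then $\xi(\iota(z))$ is the unique $c\in A$ for which $x_1^{e_l-1}(\xi-cx_1)$ lies in $K_l(z)$.
\end{proof}

\subsection{Equivariant families and quotient stacks}\label{subsec:descent}
Quotient stacks are taken in the fppf topology.

\begin{lemma}\label{lem:descent}
Let $Z$ be a $k$-scheme with an action of $G$, and let $\mathcal{X}$ be a $G$-equivariant smooth Fano $Z$-scheme. Suppose that the maps
\[
\{g\in G(S)\mid gz=z'\}\longrightarrow\Isom_S(\mathcal{X}_z,\mathcal{X}_{z'})
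\]
are bijective for all $k$-schemes $S$ and all $z,z'\in Z(S)$. Then $\mathcal{X}$ defines a fully faithful morphism $[Z/G]\to\Fano$.
\end{lemma}

\begin{proof}
The stack $[Z/G]$ is the stackification of the prestack whose objects over $S$ are the points $z\in Z(S)$, and whose arrows $z\to z'$ are the elements $g\in G(S)$ with $gz=z'$. The rule $z\mapsto\mathcal{X}_z$ is a morphism from this prestack to the stack $\Fano$, so it extends to $[Z/G]$. For any two objects of $[Z/G]$ over $S$, we obtain a morphism between their sheaves of isomorphisms in $[Z/G]$ and in $\Fano$. After an fppf covering of $S$, both objects come from points of $Z$, and this morphism of sheaves is an isomorphism by hypothesis. It is therefore an isomorphism over $S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stacks}}\label{subsec:proof2}
The three parts follow from the two previous subsections.

\begin{proof}
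Let $z_0\in R(k[R])$ be the tautological point, and define $\mathcal{X}=X(\bK(z_0))$. This is a smooth Fano $R$-scheme, and $\mathcal{X}_z=X(\bK(z))$ for every $z\in R(A)$. The isomorphisms $\varphi_{\rho(g)}\colon\mathcal{X}_z\to\mathcal{X}_{gz}$ respect composition and base change, so they define an action of $G$ on $\mathcal{X}$ that lifts the action on $R$. Proposition~\ref{prop:family} proves (i) for affine $S$. The general case follows because both sides are Zariski sheaves on $S$. Part (ii) is then Lemma~\ref{lem:descent}.

For (iii), let $G'=G\times\mathbb{G}_m$ act on $R$, with the second factor acting by scalars. The preimage $\widehat{Z}$ of $Z$ in the complement of the zero section of $R$ is a $G'$-stable locally closed subscheme, and $\widehat{Z}\to Z$ is a $G$-equivariant $\mathbb{G}_m$-torsor. Hence $[Z/G]\cong[\widehat{Z}/G']$ is a locally closed substack of $[R/G']$. Applying (ii) to the group $G'$ completes the proof.
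\end{proof}

\begin{thebibliography}{SGA1}

\bibitem[BB]{BB} J.~Blanc and M.~Brion, \emph{Abelian varieties as automorphism groups of smooth projective varieties in arbitrary characteristics}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{32} (2023).

\bibitem[BL]{BL} D.~Bragg and M.~Lieblich, \emph{Murphy's law for algebraic stacks}, preprint, 2024.

\bibitem[Br]{Brion} M.~Brion, \emph{On automorphisms and endomorphisms of projective varieties}, in: Automorphisms in birational and affine geometry, Springer Proc. Math. Stat. \textbf{79}, Springer, 2014, 59--81.

\bibitem[BS]{BS} M.~Brion and S.~Schr\"oer, \emph{The inverse Galois problem for connected algebraic groups}, preprint, 2022.

\bibitem[BT]{BT} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local. II}, Publ. Math. IH\'ES \textbf{60} (1984), 5--184.

\bibitem[CPS]{CPS} I.~Cheltsov, V.~Przyjalkowski and C.~Shramov, \emph{Fano threefolds with infinite automorphism groups}, Izv. Math. \textbf{83} (2019), 860--907.

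\bibitem[De]{Demazure} M.~Demazure, \emph{Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{3} (1970), 507--588.

\bibitem[DG]{DG} M.~Demazure and P.~Gabriel, \emph{Groupes alg\'ebriques}, Tome I, Masson, 1970.

\bibitem[DI]{DI} I.~Dolgachev and V.~Iskovskikh, \emph{Finite subgroups of the plane Cremona group}, in: Algebra, arithmetic, and geometry, Vol.~I, Progr. Math. \textbf{269}, Birkh\"auser, 2009, 443--548.

\bibitem[Fl]{Florence} M.~Florence, \emph{Realisation of linear algebraic groups as automorphism groups}, preprint, 2023.

\bibitem[GeP]{GePo} I.~M. Gelfand and V.~A. Ponomarev, \emph{Problems of linear algebra and classification of quadruples of subspaces in a finite-dimensional vector space}, Colloq. Math. Soc. J\'anos Bolyai \textbf{5}, North-Holland, 1972, 163--237.

\bibitem[GoP]{GP} N.~Gordeev and V.~Popov, \emph{Automorphism groups of finite dimensional simple algebras}, Ann. of Math. (2) \textbf{158} (2003), 1041--1065.

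\bibitem[JL]{JL} A.~Javanpeykar and D.~Loughran, \emph{Good reduction of Fano threefolds and sextic surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{18} (2018), 509--535.

\bibitem[KPS]{KPS} A.~Kuznetsov, Yu.~Prokhorov and C.~Shramov, \emph{Hilbert schemes of lines and conics and automorphism groups of Fano threefolds}, Jpn. J. Math. \textbf{13} (2018), 109--185.

\bibitem[LM]{LM} D.~Lombardo and A.~Maffei, \emph{Abelian varieties as automorphism groups of smooth projective varieties}, Int. Math. Res. Not. IMRN (2020), no.~7.

\bibitem[MM]{MM} H.~Matsumura and P.~Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. \textbf{3} (1964), 347--361.

\bibitem[Mi]{Milne} J.~S. Milne, \emph{Algebraic groups as automorphism groups of algebras}, preprint, 2020.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

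\bibitem[Va]{Vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
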